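# Zeros of three-term recurrences with linear coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rubel asked whether the Skolem–Mahler–Lech theorem extends to linear recurrences with polynomial coefficients. We prove that it does for
$$a(n)u_{n+1}=b(n)u_n+c(n)u_{n-1},$$
where $a,b,c\in\mathbb Q[x]$ have degree at most one and the initial values are arbitrary, apart from one explicit family of Gegenbauer type which we leave open. For the recurrences of Hermite, Laguerre and Pollaczek type, over any number field, we show that the height of $u_{n+1}/u_n$ is at least $\frac1{320}n\log n-O(n)$ unless the solution is hypergeometric. The bound is effective, so the Skolem problem for these recurrences is decidable.

2020 *Mathematics Subject Classification*. Primary 11B37; Secondary 11G50, 33C45, 39A06.

## 1. Introduction

In 1983, Rubel [R, Problem 16] asked whether every complex sequence satisfying a nontrivial linear recurrence with polynomial coefficients has the *SML property*. This means that its set of zeros is the union of a finite set and finitely many infinite arithmetic progressions. For constant coefficients this is the Skolem–Mahler–Lech theorem.

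Bézivin [B] and Methfessel [M] obtained the property with "finite set" weakened to "set of density zero". Bell, Burris and Yeats [BBY] proved it when the first and last coefficients of the recurrence are nonzero constants. Wibmer [W] related the question to the dynamical Mordell–Lang conjecture. The *Skolem problem* asks for an algorithm deciding whether a zero exists; for constant coefficients a solution has recently been announced in [D].

We consider the first nontrivial case with variable coefficients,
$$a(n)u_{n+1}=b(n)u_n+c(n)u_{n-1}\qquad(\deg a,\ \deg b,\ \deg c\le1).\tag{1.1}$$
Positivity and minimality for this class were studied by Kenison et al. [K20]. The difficulty with zeros is already present in $u_{n+1}=u_n-nu_{n-1}$. Its real solutions oscillate, so their asymptotics do not exclude zeros. Its companion matrix also becomes singular modulo every prime, so Skolem's $p$-adic method does not apply.

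Suppose that $ac\ne0$, and shift $n$ so that $a(n)c(n)\neq0$ for $n\ge0$. Then $v_n=a(0)\cdots a(n-1)u_n$ satisfies
$$v_{n+1}=b(n)v_n+q(n)v_{n-1}\qquad(n=1,2,3,\ldots)\tag{1.2}$$
with $q(x)=a(x-1)c(x)$. When $b(x)=b_1x+b_0$ and $q(x)=q_2(x-\rho)(x-\rho')$, we put
$$D=b_1^2+4q_2,\qquad E=b\Big(\frac{\rho+\rho'-1}2\Big).$$
We write $h$ for the absolute logarithmic Weil height on $\mathbb P^1(\overline{\mathbb Q})$. A sequence is *hypergeometric* if $v_{n+1}=R(n)v_n$ for some rational function $R$ and all large $n$.

Our two results are as follows.

**Theorem 1.1.** *Let $b,q\in\overline{\mathbb Q}[x]$ with $\deg b\le1$. Assume that the roots of $q$ are rational and are not positive integers, and that one of the following holds:*

(i) *$\deg q=1$ and $b$ is a nonzero constant;*

(ii) *$\deg q=2$, $D=0$ and $E\ne0$;*

(iii) *$\deg q=2$, $D\ne0$ and $E/\sqrt D\notin\mathbb Q$.*

*Let $(v_n)$ be a nonzero solution of (1.2) in algebraic numbers. If it is not hypergeometric, then*
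$$h(v_{n+1}:v_n)\ge\frac{n\log n}{320}-Cn\qquad\text{for all }n\ge1,\tag{1.3}$$
*where $C$ is effectively computable. Whether it is hypergeometric or not, the set $\{n:v_n=0\}$ is finite and effectively computable.*

**Theorem 1.2.** *Let $a,b,c\in\mathbb Q[x]$ have degree at most one and not all vanish. Then every complex solution of (1.1) has the SML property, except possibly when (1.1) is a constant multiple of*
$$(n+\alpha)u_{n+1}=\xi(2n+\alpha+\gamma)u_n-\eta(n+\gamma)u_{n-1},\qquad 0<\xi^2<\eta,\tag{1.4}$$
*and every prime dividing the denominator of $\alpha$ or of $\gamma$ divides the numerator or the denominator of $\xi^2/\eta$.*

*Remark* 1.1. Cases (i)–(iii) contain, respectively, the recurrences
$$H_{n+1}=2zH_n-2(n+\mu)H_{n-1},$$
$$(n+\mu+1)L_{n+1}=(2n+2\mu+\alpha+1-z)L_n-(n+\mu+\alpha)L_{n-1},$$
$$(n+\mu+1)P_{n+1}=2\big((n+\mu+\lambda+\sigma)z+\omega\big)P_n-(n+\mu+2\lambda-1)P_{n-1}$$
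of the associated Hermite, Laguerre and Pollaczek polynomials. Here the parameters are rational and $z$ is algebraic. We require $z\neq0$ in the first two, and $-1<z<1$ with $\sigma z+\omega\ne0$ in the third. So such a $z$ is a zero of only finitely many members of the family. For the ordinary Hermite and Laguerre polynomials this also follows from Schur's irreducibility theorems, which say nothing about other initial values.

For a solution that is not hypergeometric, (1.3) shows moreover that every plane algebraic curve contains only finitely many of the points $(n,v_{n+1}/v_n)$. The order $n\log n$ in (1.3) is best possible.

*Remark* 1.2. We do not settle the cases of (1.4) excepted in Theorem 1.2. This is the recurrence of the associated Gegenbauer polynomials. For it the trace in Lemma 2.1 vanishes modulo almost every prime, and our method gives nothing.

The proof uses the product of the companion matrices over a full period modulo $p$, which is the $p$-curvature of the difference equation (cf. [PS]). It also uses an interpolation determinant in the sense of Laurent [L]. Exploiting congruences modulo all small primes at once is familiar from Perelli and Zannier [PZ]. Heights were applied to first-order recurrences by Kenison et al. [K25].

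## 2. Proof of Theorem 1.1

We begin with a criterion valid for coefficients of any degree.

Let $K$ be a number field with ring of integers $\mathcal O$. Let $b,q\in\mathcal O[x]$ satisfy $d:=\deg q\ge\max\{1,2\deg b\}$, and assume that the roots of $q$ are rational and are not positive integers. Let $(v_n)$ be a nonzero solution of (1.2) in $\mathcal O$. Put
$$A(x)=\begin{pmatrix}b(x)&q(x)\\1&0\end{pmatrix},\qquad Y_n=\begin{pmatrix}v_{n+1}\\ v_n\end{pmatrix},\qquad Q_n=q(1)\cdots q(n).$$
Then $Y_n=A(n)Y_{n-1}\neq0$.

For a prime ideal $\mathfrak p$ above $p$, let $\nu$ be its normalized valuation and $\mathcal O_{\mathfrak p}$ the completion. Define
$$g_{\mathfrak p}(n)=\min\{\nu(v_n),\nu(v_{n+1})\},\qquad \beta_{\mathfrak p}(n)=\nu(Q_n)-2g_{\mathfrak p}(n),$$
$$\varepsilon_p(n)=1+\frac{\log n}{\log p}+\frac n{p^2}.$$
We drop the subscript $\mathfrak p$ when it is clear. A vector in $\mathcal O_{\mathfrak p}^2$ is *primitive* if it is nonzero modulo $\mathfrak p$.

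Call $\mathfrak p$ *good* if it is unramified, $p$ is odd, $g(0)=0$, the leading coefficient of $q$ is a $\mathfrak p$-unit, and the roots of $q$ are $p$-integral. Call a good $\mathfrak p$ *ordinary* if
$$\tau_p:=\operatorname{tr}\big(A(p)\cdots A(1)\big)\not\equiv0\pmod{\mathfrak p}.$$

**Theorem 2.1.** *Suppose that there are $C_0,\delta>0$ and a finite set $\Sigma$ of prime ideals, containing all those that are not good, with the following properties.*

(a) *Each $\mathfrak p\notin\Sigma$ is ordinary or satisfies $|\beta_{\mathfrak p}(n)|\le C_0\varepsilon_p(n)$ for all $n\ge1$.*

(b) *For all $X\ge2$,*
$$\sum_{\substack{\mathfrak p\notin\Sigma\ \mathrm{ordinary}\\ p\le X}}\frac{\log N\mathfrak p}p\ge\delta[K:\mathbb Q]\log X-C_0.$$

*If $(v_n)$ is not hypergeometric, then*
$$h(v_{n+1}:v_n)\ge\frac{\delta}{160}\,n\log n-O(n),$$
*and the implied constant is effectively computable from these data.*

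*Proof.* All implied constants below are effective and independent of $n$, $k$ and $\mathfrak p$. We may assume that $n$ is large.

**Step 1. A formula for the height.** Let $\sigma$ run over the embeddings of $K$ in $\mathbb C$, and use the maximum norm. Put
$$H(n):=[K:\mathbb Q]\,h(v_{n+1}:v_n)=\sum_\sigma\log\|\sigma Y_n\|-\sum_{\mathfrak p}g_{\mathfrak p}(n)\log N\mathfrak p.$$
The sequence $v_n/n!^{d/2}$ satisfies a recurrence with coefficients $b(n)/(n+1)^{d/2}$ and $q(n)/(n^2+n)^{d/2}$. Under each $\sigma$, its companion matrices and their inverses are bounded. Hence
$$\log\|\sigma Y_n\|=\tfrac d2\log n!+O(n)=\tfrac12\log|\sigma Q_n|+O(n).$$
The product formula for $Q_k$ now gives
$$H(k)=\frac12\sum_{\mathfrak p}\beta_{\mathfrak p}(k)\log N\mathfrak p+O(n)\qquad(0\le k\le n).\tag{2.1}$$

From $Y_k=A(k)Y_{k-1}$ and $\operatorname{adj}(A(k))Y_k=-q(k)Y_{k-1}$ we get
$$0\le g(k)-g(k-1)\le\nu(q(k)).\tag{2.2}$$
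Thus $g(k)$ and $\nu(Q_k)-g(k)$ are both nondecreasing.

Since the roots of $q$ are rational, counting multiples of $p,p^2,\ldots$ in arithmetic progressions gives the following facts for $0\le k\le n$.

- If $\mathfrak p\in\Sigma$, then $\nu(Q_k)=O(n)$, and so $\beta_{\mathfrak p}(k)=O(n)$.
- There is a constant $C_1$ such that $\nu(Q_k)=\beta_{\mathfrak p}(k)=0$ whenever $\mathfrak p$ is good and $p>C_1n$.
- For every good $\mathfrak p$,
$$\nu(Q_k)=\frac{dk}p+O(\varepsilon_p(n)).\tag{2.3}$$

Chebyshev's estimates also give
$$\sum_{\mathfrak p:\ p\le C_1n}\varepsilon_p(n)\log N\mathfrak p=O(n).\tag{2.4}$$

**Step 2. An ordinary prime has at most one turning point.** Let $\mathfrak p$ be ordinary. We claim that there is $t=t_{\mathfrak p}\in\{0,p,2p,\ldots\}\cup\{\infty\}$ such that
$$g(k)=\nu(Q_k)\quad(0\le k\le t-p),\qquad g(k)=g(t)\quad(k\ge t).\tag{2.5}$$

Let $Z_k=p^{-g(k)}Y_k$, a primitive vector, and let $\Psi_j=A(jp+p)\cdots A(jp+1)$. All the $\Psi_j$ have the same reduction $\Psi$ modulo $\mathfrak p$. Since $q$ has a root in $\mathbb F_p$, we have $\det\Psi=0$. Therefore
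$$\Psi^2=\tau_p\Psi,\qquad\operatorname{adj}\Psi=\tau_pI-\Psi.$$
Let $t=j_0p$, where $j_0$ is the least $j$ with $\Psi Z_{jp}\not\equiv0\pmod{\mathfrak p}$. Put $t=\infty$ if there is no such $j$.

If $\Psi Z_{jp}\not\equiv0$, then $g(jp+p)=g(jp)$ and $Z_{jp+p}=\Psi_jZ_{jp}$. Hence $\Psi Z_{jp+p}\equiv\tau_p\Psi Z_{jp}\not\equiv0$. By induction and monotonicity, $g$ is constant from $t$ onwards.

If $j+1<j_0$, then $\operatorname{adj}(\Psi_j)Z_{jp+p}\equiv\tau_pZ_{jp+p}$ is primitive. Since $\operatorname{adj}(\Psi_j)Y_{jp+p}=(\det\Psi_j)Y_{jp}$, we obtain
$$g(jp+p)=g(jp)+\nu(\det\Psi_j).$$
So $\nu(Q_k)-g(k)$ vanishes at the multiples of $p$ up to $t-p$. By monotonicity it vanishes for all $k\le t-p$. This proves (2.5).

**Step 3. Earlier heights are bounded by later ones.** By (2.2), (2.3) and (2.5), an ordinary prime satisfies
$$\beta_{\mathfrak p}(k)=\frac dp\big(k-2\min\{k,t\}\big)+O(\varepsilon_p(n))\qquad(0\le k\le n).$$
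The main term is convex in $k$ and vanishes at $k=0$. Hence
$$\beta_{\mathfrak p}(k)\le\frac kn\,\beta_{\mathfrak p}(n)+O(\varepsilon_p(n)).$$
By (a), this inequality also holds for the other $\mathfrak p\notin\Sigma$. We sum over $\mathfrak p$ and use (2.1), (2.4) and $H(n)\ge0$ to get
$$H(k)\le H(n)+O(n)\qquad(0\le k\le n).\tag{2.6}$$

**Step 4. Polynomial approximation.** Divide the ordinary $\mathfrak p\notin\Sigma$ with $p\le\sqrt n$ into two classes, according as $t_{\mathfrak p}\ge n/2$ or $t_{\mathfrak p}<n/2$. By (b), one class $\mathcal S$ satisfies
$$\sum_{\mathfrak p\in\mathcal S}\frac{\log N\mathfrak p}p\ge\frac{\delta[K:\mathbb Q]}4\log n-O(1).\tag{2.7}$$
Let $W=\mathbb Z\cap[0,n/4]$ if $\mathcal S$ is the first class, and $W=\mathbb Z\cap[3n/4,n]$ if it is the second.

Fix $\mathfrak p\in\mathcal S$ and put $J=\lfloor n/(4p)\rfloor-1\ge1$. We claim that for each residue $r$ modulo $p$ there is $V_r\in\mathcal O[x]^2$ such that
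$$Z_k\equiv e_kV_r(k)\pmod{p^J}\qquad(k\in W,\ k\equiv r\bmod p),\tag{2.8}$$
with units $e_k\in\mathcal O_{\mathfrak p}^\times$.

For the first class take
$$M(x)=\operatorname{adj}\big(A(x+Jp)\cdots A(x+1)\big),\qquad k'=k+Jp\le t-p.$$
For the second class take
$$M(x)=A(x)\cdots A(x-Jp+1),\qquad k'=k-Jp\ge t.$$
In both cases (2.5) shows that $M(k)Z_{k'}$ is a unit multiple of $Z_k$. Also $p^J\mid\det M(k)$, since $q(i)\equiv0\pmod{\mathfrak p}$ for at least $J$ of any $Jp$ consecutive integers $i$.

In particular $M(k)\not\equiv0\pmod{\mathfrak p}$, and this reduction depends only on $r$. Let $V_r(x)$ be a column of $M(x)$ that is primitive at $x=r$. Both $V_r(k)$ and $Z_k$ lie in $M(k)\mathcal O_{\mathfrak p}^2$, so $p^J$ divides their determinant. As both vectors are primitive, (2.8) follows.

**Step 5. A nonzero determinant.** Put $m=\lfloor n/10\rfloor$ and consider the rows
$$\big(k^iv_k,\ k^iv_{k+1}\big)_{0\le i<m}\qquad(k\in W).\tag{2.9}$$
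We show that they have rank $2m$.

Otherwise there are $F,G\in K[x]$ of degree less than $m$, not both zero, with $F(k)v_k+G(k)v_{k+1}=0$ on $W$. Put $T=(F,-G)^{\mathsf T}$. Then $T(k)$ is a multiple of $Y_k$ for $k\in W$. So the polynomial
$$\det\big(T(x),\,A(x)T(x-1)\big)$$
has at least $|W|-1$ zeros. Its degree is at most $2m+d<|W|-1$, so it vanishes identically.

Divide $T$ by $\gcd(F,G)$. The identity persists, $T(k)$ is now never zero, and $T(k)$ is still proportional to $Y_k$ for some $k\in W$. Since $A(1),A(2),\ldots$ are invertible, $T(k)$ is proportional to $Y_k$ for every $k\geq 0$. Here $G\ne0$, because $(v_n)$ has no two consecutive zeros. So $(v_n)$ is hypergeometric, contrary to assumption.

We may therefore choose $\mathcal I\subseteq W$ with $|\mathcal I|=2m$ such that the rows (2.9) with $k\in\mathcal I$ have determinant $\Delta'\ne0$. Let $\Delta\in\mathcal O$ be the same determinant with $\binom ki$ in place of $k^i$. Then
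$$\Delta'=\Delta\prod_{i<m}i!^2.$$

**Step 6. Estimates for the determinant.** For every $\mathfrak p$ and every $\sigma$,
$$\nu(\Delta)\ge\sum_{k\in\mathcal I}g_{\mathfrak p}(k),\qquad|\sigma\Delta|\le(2m)!\,2^{2mn}\prod_{k\in\mathcal I}\|\sigma Y_k\|.\tag{2.10}$$

We improve the first bound for $\mathfrak p\in\mathcal S$. Suppose that $\mathcal I$ has $s_r$ elements congruent to $r$ modulo $p$, so that $s_r\le J+2$. Divide the $k$th row of $\Delta'$ by $p^{g(k)}e_k$. By (2.8), the rows in the class $r$ become congruent modulo $p^J$ to the values $P_r(k)$ of a single polynomial vector $P_r\in\mathcal O[x]^{2m}$.

Write $P_r(r+px)=\sum_ip^ix^iP_{r,i}$ with $P_{r,i}\in\mathcal O^{2m}$. Each of these rows is an $\mathcal O_{\mathfrak p}$-linear combination of the vectors $p^iP_{r,i}$ with $i<J$ and of vectors divisible by $p^J$. Expand the determinant multilinearly. In a nonzero term each $P_{r,i}$ occurs at most once. Therefore
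$$\nu(\Delta')-\sum_{k\in\mathcal I}g(k)\ge\sum_r\sum_{i<s_r}\min\{i,J\}\ge\sum_r\left(\binom{s_r}2-1\right)\ge\frac{2m^2}p-m-p,$$
where the last step is Cauchy's inequality with $\sum_rs_r=2m$. Since $p\ge3$,
$$\nu\Big(\prod_{i<m}i!^2\Big)\le\frac{m^2}{p-1}\le\frac{3m^2}{2p}.$$
Hence
$$\nu(\Delta)\ge\sum_{k\in\mathcal I}g_{\mathfrak p}(k)+\frac{m^2}{2p}-m-p\qquad(\mathfrak p\in\mathcal S).\tag{2.11}$$

Apply the product formula to $\Delta\ne0$. By (2.7), (2.10) and (2.11),
$$\sum_{k\in\mathcal I}H(k)\ge\frac{\delta[K:\mathbb Q]}8\,m^2\log n-O(n^2).$$
By (2.6), the left side is at most $2mH(n)+O(n^2)$. Since $m=\lfloor n/10\rfloor$, the theorem follows. ∎

For the rest of this section, $b$ and $q$ also satisfy the hypotheses of Theorem 1.1. Let $\rho$ be a root of $q$, and let $q_2$ be the coefficient of $x^2$ in $q$. Put $B=b(\rho)$ and $S=q(\rho+1)$, so that
$$b(x+\rho)=b_1x+B,\qquad q(x+\rho)=x\big(q_2(x-1)+S\big).$$
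Define
$$R(z)=1-b_1z-q_2z^2,\qquad f(z)=\frac{B+Sz}{R(z)}=\sum_{k\ge0}f_kz^k.$$

If $\deg q=2$, put $s=1+\rho-\rho'\in\mathbb Q$. Then $S=q_2s$ and $E=B-b_1s/2$. Write $R(z)=(1-\lambda_1z)(1-\lambda_2z)$, and enlarge $K$ so that $\lambda_1,\lambda_2\in K$. In case (iii), put
$$\theta=\frac E{\lambda_1-\lambda_2},\qquad\theta_1=\frac s2+\theta,\qquad\theta_2=\frac s2-\theta.$$
Then $\theta\notin\mathbb Q$, and
$$f(z)=\frac{\theta_1\lambda_1}{1-\lambda_1z}+\frac{\theta_2\lambda_2}{1-\lambda_2z}.\tag{2.12}$$

**Lemma 2.1.** *Let $\mathfrak p$ be good, with $\mathfrak p\nmid D$ in case* (iii). *Then, modulo $\mathfrak p$,*
$$\tau_p\equiv\begin{cases}b_0^{\,p}&\text{in case (i)},\\ E^p&\text{in case (ii)},\\ (\theta^p-\theta)(\lambda_1-\lambda_2)^p&\text{in case (iii)}.\end{cases}$$

*Proof.* The number $\rho$ is congruent to an integer modulo $p$, and the trace is invariant under cyclic permutations. So
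$$\tau_p\equiv\operatorname{tr}\big(A(\rho+p-1)\cdots A(\rho)\big).$$
The second column of $A(\rho)$ is zero. Hence this trace equals $w_p$, where $w_{-1}=0$, $w_0=1$ and
$$w_{k+1}=(b_1k+B)w_k+k\big(q_2(k-1)+S\big)w_{k-1}.$$
This recurrence says that $y=\sum_kw_kz^k/k!$ satisfies $y'=fy$. By the exponential formula,
$$w_p=\sum_{\pi\in S_p}\ \prod_{\text{cycles }\Gamma\text{ of }\pi}f_{|\Gamma|-1}.$$
Let a fixed $p$-cycle act on the symmetric group $S_p$ by conjugation. Its fixed points are the identity and $p-1$ cycles of length $p$. This gives the classical congruence of Jacobson,
$$w_p\equiv B^p-f_{p-1}\pmod{\mathfrak p}.$$

In case (i) we have $B=b_0$ and $f_{p-1}=0$.

In case (ii) we have $\lambda_1=\lambda_2=\lambda=b_1/2$ and $S=-s\lambda^2$. Thus
$$f_{p-1}=pB\lambda^{p-1}+(p-1)S\lambda^{p-2}\equiv s\lambda^p\equiv(s\lambda)^p,$$
and $w_p\equiv(B-s\lambda)^p=E^p$.

In case (iii), (2.12) gives
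$$w_p\equiv\sum_{i=1}^2(\theta_i^p-\theta_i)\lambda_i^p\equiv(\theta^p-\theta)(\lambda_1-\lambda_2)^p.\qquad∎$$

**Lemma 2.2.** *In case* (iii), *let $\mathfrak p$ be good and suppose that $\theta\in\mathbb Z_p\subseteq\mathcal O_{\mathfrak p}$. Then $\beta_{\mathfrak p}(n)=O(\varepsilon_p(n))$, uniformly in $\mathfrak p$.*

*Proof.* Take any solution $(\tilde v_n)$ of (1.2) with $\tilde v_0,\tilde v_1\in\mathcal O_{\mathfrak p}$. Write $\tilde v_n=u_n\prod_{k=1}^n(k-\rho)$ and $U=\sum_nu_nz^n$. For $n\ge1$ we have
$$(n+1-\rho)u_{n+1}=\big(b_1(n-\rho)+B\big)u_n+\big(q_2(n-1-\rho)+S\big)u_{n-1}.$$
With $\vartheta=z\,d/dz$, this says that
$$R\cdot(\vartheta-\rho)U-z(B+Sz)U=L,\qquad L=-\rho\tilde v_0+\big(\tilde v_1-b(0)\tilde v_0\big)z.$$

By (2.12), the series $y=(1-\lambda_1z)^{-\theta_1}(1-\lambda_2z)^{-\theta_2}$ satisfies $y'=fy$. It is a unit of $\mathcal O_{\mathfrak p}[[z]]$, because $\theta_1,\theta_2\in\mathbb Z_p$. Hence
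$$(\vartheta-\rho)\frac Uy=\frac L{Ry}\in\mathcal O_{\mathfrak p}[[z]].$$
It follows that $\nu(u_n)\ge-\max_{1\le k\le n}\nu(k-\rho)$, and so $\nu(\tilde v_n)\ge n/p-O(\varepsilon_p(n))$.

Thus every entry of $\Phi=A(n)\cdots A(1)$ has valuation at least $n/p-O(\varepsilon_p(n))$. From $Y_n=\Phi Y_0$ and $\operatorname{adj}(\Phi)Y_n=\pm Q_nY_0$ we get
$$\frac np-O(\varepsilon_p(n))\le g(n)\le\nu(Q_n)-\frac np+O(\varepsilon_p(n)).$$
Now apply (2.3) with $d=2$. ∎

*Proof of Theorem* 1.1. Replace $v_n$ by $e^{n+1}v_n$ for a suitable positive integer $e$. This makes $b$, $q$ and $(v_n)$ integral over a number field $K$. It preserves (i)–(iii) and changes the height by $O(1)$. We verify the hypotheses of Theorem 2.1 with $\delta=1/2$.

In cases (i) and (ii), Lemma 2.1 shows that all primes outside a computable finite set are ordinary. So (a) holds, and (b) follows from Mertens' theorem.

In case (iii), let $\Sigma$ consist of the primes that are not good, those dividing $D$, and those dividing the leading coefficient or the discriminant of the minimal polynomial of $\theta$ over $\mathbb Z$. Suppose that $\mathfrak p\notin\Sigma$ is not ordinary. By Lemma 2.1, $\theta$ is congruent to a rational integer modulo $\mathfrak p$. Hensel's lemma then gives $\theta\in\mathbb Z_p$, so (a) follows from Lemma 2.2.

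Such a $\mathfrak p$ lies above a prime of degree one of $K_0=\mathbb Q(\theta)$. Mertens' theorem for number fields states that
$$\sum_{N\mathfrak q\le X}\frac{\log N\mathfrak q}{N\mathfrak q}=\log X+O(1),$$
where $\mathfrak q$ runs over the prime ideals of $K_0$ and the error is effective (see [GL]). Hence the primes that are not ordinary contribute at most $[K:K_0]\log X+O(1)$ to
$$\sum_{\mathfrak p:\ p\le X}\frac{\log N\mathfrak p}p=[K:\mathbb Q]\log X+O(1).$$
Since $[K_0:\mathbb Q]\ge2$, (b) holds. Theorem 2.1 now gives (1.3).

If $v_n=0$, then $h(v_{n+1}:v_n)=0$. So all zeros of a solution that is not hypergeometric satisfy $n\le \exp(320C)$.

Petkovšek's algorithm [Pe] finds all hypergeometric solutions of (1.2). It therefore decides whether $(v_n)$ is one of them. If it is, we obtain an index beyond which $v_n=0$ implies $v_{n+1}=0$. As $Y_n\ne0$, there are no zeros beyond that index. In both cases the zeros can be listed. ∎

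## 3. Proof of Theorem 1.2

In the next two lemmas, $b,q\in\mathbb Q[x]$ are nonzero, $q(n)\ne0$ for $n\ge1$, and $(v_n)$ is a nonzero rational solution of (1.2). For large $n$ put
$$\kappa(n)=-\frac{q(n)}{b(n)b(n-1)}.$$
Both lemmas are classical in nature.

**Lemma 3.1.** *Suppose that $\kappa(n)\le1/4$ for all large $n$, or that $|\kappa(n)|_\ell<1$ for some prime $\ell$ and all large $n$. Then $(v_n)$ has finitely many zeros.*

*Proof.* Let $v_k=0$ with $k$ large. The ratios $r_n=v_{n+1}/(b(n)v_n)$ satisfy
$$r_{k+1}=1,\qquad r_n=1-\frac{\kappa(n)}{r_{n-1}}.$$
By induction, for all $n>k$ we have $r_n\ge1/2$ in the first case and $|r_n|_\ell=1$ in the second. So there is no later zero. ∎

**Lemma 3.2.** *Suppose that $b,q\in\mathbb Z_\ell[x]$ for some prime $\ell$, and that $q(n)$ is an $\ell$-adic unit for every integer $n$. Then $(v_n)$ has the SML property.*

*Proof.* We use Skolem's method, as in [BBY]. Scale $(v_n)$ so that it lies in $\mathbb Z_\ell$. Put $N=\ell^4\,|\mathrm{GL}_2(\mathbb Z/\ell^2\mathbb Z)|$ and fix $0\le r<N$. The polynomial map
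$$\varphi(x,Y)=\Big(x+\frac N{\ell^2},\ A(r+\ell^2x+N)\cdots A(r+\ell^2x+1)\,Y\Big)$$
is coefficientwise congruent to the identity modulo $\ell^2$. Moreover
$$\varphi^j(0,Y_r)=\big(jN/\ell^2,\ Y_{r+jN}\big).$$

By Poonen [Po, Theorem 1], if a polynomial self-map of $\mathbb Z_\ell^3$ is congruent to the identity modulo $\ell^e$ with $e>1/(\ell-1)$, then its $j$th iterate is given by a power series in $j$ converging on $\mathbb Z_\ell$. By Strassmann's theorem, $j\mapsto v_{r+jN}$ therefore vanishes identically or has finitely many zeros. ∎

*Proof of Theorem* 1.2. If $ac=0$, then $(u_n)$ is eventually zero or eventually nonzero. So let $ac\ne0$, shift $n$, and pass to (1.2). The roots of $q(x)=a(x-1)c(x)$ are rational.

We may assume that $(v_n)$ is nonzero and has a zero. It is then a scalar multiple of a rational solution, so we may take it to be rational. If $b=0$, each parity class consists entirely of zeros or contains none. Assume from now on that $b\ne0$.

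*Case* 1: $\deg q\le1$. If $\deg b=1$, then $\kappa(n)\to0$ and Lemma 3.1 applies. If $b$ and $q$ are both constant, we use the Skolem–Mahler–Lech theorem. Otherwise Theorem 1.1(i) applies.

*Case* 2: $\deg q=2$ and $D>0$. If $b_1\ne0$, then $\kappa(n)\to-q_2/b_1^2<1/4$. If $b_1=0$, then $q_2>0$, so $\kappa(n)<0$ for large $n$. Lemma 3.1 applies in both situations.

*Case* 3: $\deg q=2$ and $D=0$. If $E\ne0$, Theorem 1.1(ii) applies. If $E=0$, put $\lambda=b_1/2$. Then
$$b(x)=\lambda(2x+1-\rho-\rho'),\qquad q(x)=-\lambda^2(x-\rho)(x-\rho').$$
The sequence $z_n=v_n\big/\big(\lambda^n\prod_{k=1}^n(k-\rho')\big)$ satisfies
$$(n+1-\rho')(z_{n+1}-z_n)=(n-\rho)(z_n-z_{n-1}).$$
So it is eventually strictly monotone or a nonzero constant, and it has finitely many zeros.

*Case* 4: $\deg q=2$ and $D<0$. If $E\ne0$, then $E/\sqrt D$ is not real and Theorem 1.1(iii) applies.

Suppose that $E=0$. Let $-\alpha$ and $-\gamma$ be the roots of $a$ and $c$. Then $\{\rho,\rho'\}=\{1-\alpha,-\gamma\}$, so $b$ vanishes at $-(\alpha+\gamma)/2$. Since $b\ne0$ and $D<0$, the recurrence has the form (1.4).

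If it is not one of the excepted cases, there is a prime $\ell$ with
$$|\eta/\xi^2|_\ell=1,\qquad\Lambda:=\max\{|\alpha|_\ell,|\gamma|_\ell\}>1.$$
These conditions are not affected by the shift of $n$. Replacing $u_n$ by $u_n/\xi^n$, we may assume that $\xi=1$ and $|\eta|_\ell=1$. Then
$$\kappa(n)=\frac{\eta\,(n+\alpha-1)(n+\gamma)}{(2n+\alpha+\gamma)(2n+\alpha+\gamma-2)}.$$

If $|\alpha|_\ell\ne|\gamma|_\ell$, the denominator has $\ell$-adic absolute value $\Lambda^2$ and the numerator has smaller absolute value. So Lemma 3.1 applies.

If $|\alpha|_\ell=|\gamma|_\ell$, divide (1.4) by $\alpha$. All three coefficients then lie in $\mathbb Z_\ell[n]$, and the first and last are units at every integer. So Lemma 3.2 applies to the corresponding recurrence (1.2). ∎
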